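\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\da}{\downarrow}

\title{Majorization for ${\rm SU}(1,1)$ Cloning Channels:\\ an Approach via Pascal Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the majorization conjecture of Lieb and Solovej for the quantum channels between discrete series representations of ${\rm SU}(1,1)$: the output of a coherent state majorizes the output of every other state. When the two weights differ by an integer, we show more generally that passive states are optimal among all inputs with a given spectrum. As a consequence, hyperbolic disks maximize the sum of the first $k$ eigenvalues of Bergman and wavelet localization operators, for every $k$. The case $k=1$ is due to Kulikov and to Ramos and Tilli. We realize the representations on $L^2$ spaces of Pascal laws, split the raising and lowering operators into two factors, and combine the Papangelou identity with a degree argument on Grassmannians.
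\end{abstract}

\section{Introduction}

Coherent states are expected to be the most concentrated states of a quantum system with symmetry. Lieb \cite{Lieb} proved this for the Heisenberg group, in the form of Wehrl's conjecture that coherent states minimize the entropy of the Husimi function. The spin case was settled much later by Lieb and Solovej \cite{LS14}, through a stronger and purely quantum statement. They considered the cloning channel from one representation to a larger one, and proved that the output eigenvalues for a coherent input majorize those for any other input. The entropy inequality is the classical limit of this statement. The same majorization holds for symmetric representations of ${\rm SU}(N)$ \cite{LS16} and for the bosonic amplifier \cite{LS14,MGH}.

For ${\rm SU}(1,1)$, Lieb and Solovej \cite{LS21} conjectured both the Wehrl-type inequality and the majorization for the corresponding channels. The first conjecture was proved by Kulikov \cite{Kulikov}; see also \cite{Frank,RT}. These proofs follow a method of Nicola and Tilli \cite{NT}, which applies the isoperimetric inequality to the level sets of the Husimi function. They concern the classical limit and do not control the output eigenvalues of the channels. Van Haastrecht \cite{vH} studied the passage from the channels to that limit. To our knowledge, the majorization conjecture has remained open.

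Here we prove it, for all real weights (Theorem~\ref{thm:coherent}). The proof goes through a finer result. A state is \emph{passive} if it is diagonal in the number basis with non-increasing entries. For integer increments of the weight, we show that among all inputs with a given spectrum, the output of the passive one majorizes the others (Theorem~\ref{thm:passive}). This is the ${\rm SU}(1,1)$ counterpart of a theorem of De Palma, Trevisan and Giovannetti \cite{DTG} on one-mode Gaussian channels. Its classical limit (Theorem~\ref{thm:FK}) corresponds to De Palma's result \cite{DP} for the Heisenberg group. It extends the Faber--Krahn inequality of \cite{Kulikov,RT} from the largest eigenvalue of a localization operator to the sum of the $k$ largest (Corollary~\ref{cor:FK}). Beyond the largest eigenvalue, the Hilbert--Schmidt norm was treated by Nicola and Riccardi \cite{NR}. Our argument uses no isoperimetric inequality.

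We write the representations as in the algebraic approach of Floreani, Jansen and Wagner \cite{FJW} to intertwinings of particle systems, which builds on \cite{CFGGR}. They represent $\mathfrak{su}(1,1)$ by operators that add and remove particles, in the $L^2$ space of a Pascal law. A Papangelou identity makes these operators adjoint to each other, and the group acts on exponential vectors by M\"obius transforms. In that realization, the intertwiner behind the cloning channel is simply the addition of two independent Pascal variables. We write the raising and lowering operators as products of two operators $A$, $B$ that pass through the Pascal law with the next shape parameter. The Papangelou identity then reads
\[
 B^*B-A^*A=I,
\]
and one step of the dual channel has the two-term inverse $N\mapsto BNB^*-ANA^*$.

This inverse is not a positive map, and the main new ingredient is a way to estimate its eigenvalues nevertheless. For every projection $P$, the operator $B^*PB-A^*PA$ has no spectrum in $(0,1)$. The gap defines a continuous map between Grassmannians, which is onto for topological reasons (Lemma~\ref{lem:degree}). The remaining tools are borrowed. We compare partial sums of eigenvalues step by step as in \cite{DTG}. The exchange of a channel with its complement, and the classical limit, are modeled on \cite{DP,LS14,MGH}.

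Two questions are not answered here. We do not know whether Theorem~\ref{thm:passive} holds for non-integer increments when the input is mixed. We also make no claim about ${\rm SU}(N,1)$ for $N\geq2$, where the one-step estimate is no longer sharp.

Section~\ref{sec:setting} defines the representations and channels and states the results. Section~\ref{sec:papangelou} contains the factorization and the inversion formula. Sections~\ref{sec:passive}, \ref{sec:classical} and~\ref{sec:coherent} prove Theorems~\ref{thm:passive}, \ref{thm:FK} and~\ref{thm:coherent}, in this order. Appendix~\ref{app} translates the setting into the language of Bergman spaces.

\section{Setting and main results}\label{sec:setting}

Scalar products are antilinear in the first argument, projections are orthogonal, and $ff^*$ is the operator $g\mapsto\la f,g\ra f$. A \emph{state} is a positive operator of trace one. For a positive bounded operator $\sigma$ we put
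\[
 S_k(\sigma)=\sup\{\tr(P\sigma)\colon P\text{ a projection of rank }k\}.
\]
If $\sigma$ is compact, this is the sum of its $k$ largest eigenvalues. A state $\sigma'$ \emph{majorizes} a state $\sigma$ if $S_k(\sigma)\leq S_k(\sigma')$ for all $k\in\N$.

\subsection{Pascal laws and the discrete series}

Fix $p\in(0,1)$; no result depends on its value. For $\alpha>0$ let
\[
 \pi_\alpha(n)=(1-p)^\alpha\frac{(\alpha)_n}{n!}p^n,\qquad n\in\N_0,
\]
be the Pascal law, where $(\alpha)_n=\alpha(\alpha+1)\cdots(\alpha+n-1)$. Let $\cH_\alpha=L^2(\N_0,\pi_\alpha)$. The normalized indicators $e_n=\pi_\alpha(n)^{-1/2}\mathbf 1_{\{n\}}$ form an orthonormal basis. We write $V_d$ for the span of $e_0,\dots,e_{d-1}$ and $\Pi_d$ for the projection onto $V_d$. The same symbols are used for all $\alpha$.

As in \cite[Section~2.3]{FJW}, with a single site, the operators
\[
 k^+f(n)=\frac{n}{\sqrt p}f(n-1),\qquad k^-f(n)=\sqrt p\,(\alpha+n)f(n+1),\qquad k^0f(n)=\Bigl(n+\frac\alpha2\Bigr)f(n)
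\]
represent $\mathfrak{su}(1,1)$. This is the representation with lowest weight $\alpha/2$. For $\alpha>1$ it belongs to the discrete series of the universal cover of ${\rm SU}(1,1)$.

For $z$ in the open unit disk $\D$, the exponential vector is $\cE_z(n)=(z/\sqrt p)^n$. Its normalized version is
\begin{equation}\label{eq:psi}
 \psi_z=\Bigl(\frac{1-|z|^2}{1-p}\Bigr)^{\alpha/2}\cE_z=\bigl(1-|z|^2\bigr)^{\alpha/2}\sum_{n\geq0}\sqrt{\frac{(\alpha)_n}{n!}}\,z^ne_n ,
\end{equation}
and the states $\psi_z\psi_z^*$ are the \emph{coherent states}. The unitaries $U_\alpha(\xi)=\exp(\xi k^+-\bar\xi k^-)$ act by
\begin{equation}\label{eq:mobius}
 U_\alpha(\xi)\cE_z=(\cosh|\xi|)^{-\alpha}(1+\bar wz)^{-\alpha}\,\cE_{(z+w)/(1+\bar wz)},\qquad w=\frac{\xi}{|\xi|}\tanh|\xi|;
\end{equation}
see \cite[Proposition~5.1]{FJW} and \cite{Bargmann}.

The \emph{Husimi function} of a bounded operator $\rho$ on $\cH_\alpha$ is $u_\rho(z)=\la\psi_z,\rho\psi_z\ra$. Expanding in $z$ and $\bar z$ shows that it determines $\rho$. Let $\mu$ be the hyperbolic measure $\pi^{-1}(1-|z|^2)^{-2}\dd^2z$ on $\D$. A beta integral gives
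\begin{equation}\label{eq:resolution}
 (\alpha-1)\int_\D\psi_z\psi_z^*\,\mu(\dd z)=I,\qquad\alpha>1 .
\end{equation}
The centered disk with $\mu$-measure $s$ is $D_s=\{z\colon|z|^2<s/(1+s)\}$.

\subsection{Cloning channels}

Let $\alpha,\beta>0$ and $\gamma=\alpha+\beta$. Since $\pi_\alpha*\pi_\beta=\pi_\gamma$, the map
\[
 J\colon\cH_\gamma\to\cH_\alpha\otimes\cH_\beta,\qquad JF(n_1,n_2)=F(n_1+n_2),
\]
is an isometry. In the number basis,
\begin{equation}\label{eq:q}
 Je_n=\sum_{j=0}^n\sqrt{q(j|n)}\;e_j\otimes e_{n-j},\qquad q(j|n)=\binom nj\frac{(\alpha)_j(\beta)_{n-j}}{(\gamma)_n}.
\end{equation}
By \eqref{eq:psi} we have $J\psi_z=\psi_z\otimes\psi_z$. The exponential vectors are total, so \eqref{eq:mobius} yields the intertwining relation $JU_\gamma(\xi)=(U_\alpha(\xi)\otimes U_\beta(\xi))J$. Thus $J$ identifies $\cH_\gamma$ with the component of lowest weight in the tensor product.

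For bounded $\rho$ on $\cH_\alpha$ and trace class $\tau$ on $\cH_\gamma$, define
\[
 \Lambda_{\alpha,\beta}(\rho)=J^*(\rho\otimes I)J,\qquad\cL_{\alpha,\beta}(\tau)=\tr_{\cH_\beta}(J\tau J^*).
\]
These maps are completely positive and dual to each other: $\tr(\tau\Lambda_{\alpha,\beta}(\rho))=\tr(\rho\cL_{\alpha,\beta}(\tau))$. Moreover,
\begin{equation}\label{eq:husimi}
 u_{\Lambda_{\alpha,\beta}(\rho)}=u_\rho .
\end{equation}
Hence $\Lambda_{\alpha,\beta+\beta'}=\Lambda_{\alpha+\beta,\beta'}\circ\Lambda_{\alpha,\beta}$, and dually
\begin{equation}\label{eq:compose}
 \cL_{\alpha,\beta+\beta'}=\cL_{\alpha,\beta}\circ\cL_{\alpha+\beta,\beta'}.
\end{equation}
For $\alpha>1$, equations \eqref{eq:resolution} and \eqref{eq:husimi} show that
\[
 \mathcal C_{\alpha,\beta}=\frac{\alpha-1}{\gamma-1}\,\Lambda_{\alpha,\beta}
\]
preserves the trace. This is the \emph{cloning channel} of \cite{LS21}. By the intertwining relation, all coherent states have unitarily equivalent outputs. The output of $\psi_0=e_0$ is diagonal, with decreasing entries $\frac{\alpha-1}{\gamma-1}\frac{(\beta)_n}{(\gamma)_n}$.

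\subsection{Majorization by coherent states}

The first theorem is the conjecture of Lieb and Solovej, together with the cases of equality.

\begin{Theorem}\label{thm:coherent}
Let $\alpha>1$ and $\beta>0$. For every state $\rho$ on $\cH_\alpha$ and all $k\in\N$,
\begin{equation}\label{eq:main}
 S_k\bigl(\mathcal C_{\alpha,\beta}(\rho)\bigr)\leq\frac{\alpha-1}{\alpha+\beta-1}\sum_{n=0}^{k-1}\frac{(\beta)_n}{(\alpha+\beta)_n}.
\end{equation}
That is, the output of a coherent state majorizes $\mathcal C_{\alpha,\beta}(\rho)$. The von Neumann entropy of $\mathcal C_{\alpha,\beta}(\rho)$ is minimal if and only if $\rho$ is a coherent state.
\end{Theorem}

\subsection{Passive states}

Let $\rho$ be a positive compact operator on $\cH_\alpha$. Let $r_0\geq r_1\geq\cdots$ be its positive eigenvalues, repeated according to multiplicity and followed by zeros if the rank is finite. The \emph{passive rearrangement} of $\rho$ is
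\[
 \rho^\da=\sum_{j\geq0}r_j\,e_je_j^* .
\]

\begin{Theorem}\label{thm:passive}
Let $\alpha>0$ and $\beta\in\N$. For every positive compact operator $\rho$ on $\cH_\alpha$ and all $k\in\N$,
\[
 S_k\bigl(\Lambda_{\alpha,\beta}(\rho)\bigr)\leq\tr\bigl(\Pi_k\Lambda_{\alpha,\beta}(\rho^\da)\bigr)=\sum_{n=0}^{k-1}\sum_{j=0}^nq(j|n)\,r_j .
\]
In particular, if $\alpha>1$ and $\rho$ is a state, then $\mathcal C_{\alpha,\beta}(\rho^\da)$ majorizes $\mathcal C_{\alpha,\beta}(\rho)$.
\end{Theorem}

For integer $\beta$, inequality \eqref{eq:main} already follows from the rank-one case and the convexity of $S_k$.

\subsection{Eigenvalue sums of localization operators}

Letting $\beta$ tend to infinity gives a statement about Husimi functions.

\begin{Theorem}\label{thm:FK}
Let $\alpha>0$ and let $\rho$ be a positive compact operator on $\cH_\alpha$. For every Borel set $\Omega\subset\D$ with $\mu(\Omega)=s<\infty$,
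\[
 \int_\Omega u_\rho\,\dd\mu\leq\int_{D_s}u_{\rho^\da}\,\dd\mu .
\]
\end{Theorem}

For $\alpha>1$ and $\rho$ of rank one, this is the inequality of \cite{Kulikov,RT}. For $\alpha>1$, the \emph{localization operator} of $\Omega$ on $\cH_\alpha$ is
\[
 T_\Omega=(\alpha-1)\int_\Omega\psi_z\psi_z^*\,\mu(\dd z).
\]

\begin{Corollary}\label{cor:FK}
\begin{enumerate}
\item[(a)] Let $\alpha>1$ and $\mu(\Omega)=s<\infty$. Then $S_k(T_\Omega)\leq S_k(T_{D_s})$ for all $k\in\N$.
\item[(b)] Let $\alpha>0$, let $\rho$ be positive and compact, and let $\Phi\colon[0,\infty)\to[0,\infty)$ be convex with $\Phi(0)=0$. Then $\int\Phi(u_\rho)\,\dd\mu\leq\int\Phi(u_{\rho^\da})\,\dd\mu$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(a) If $P$ is a projection of rank $k$, then $P^\da=\Pi_k$ and
\[
 \tr(PT_\Omega)=(\alpha-1)\int_\Omega u_P\,\dd\mu\leq(\alpha-1)\int_{D_s}u_{\Pi_k}\dd\mu=\tr(\Pi_kT_{D_s})\leq S_k(T_{D_s}).
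\]
(b) The function $\Phi$ is a positive mixture of the functions $(x-t)_+$, $t\geq0$. For these, the claim follows from $\int(u-t)_+\dd\mu=\sup_{\mu(\Omega)<\infty}\int_\Omega(u-t)\,\dd\mu$.
\end{proof}

By part (a), disks also maximize every Schatten norm of $T_\Omega$ among sets of given measure.

\section{Papangelou identity and the inverse of one step}\label{sec:papangelou}

For a single site, the Papangelou identity of \cite[Proposition~3.1]{FJW} is
\[
 (n+1)\pi_\alpha(n+1)=p(\alpha+n)\pi_\alpha(n).
\]
Both sides equal $\frac{p\alpha}{1-p}\pi_{\alpha+1}(n)$. Define two maps from the finitely supported functions in $\cH_\alpha$ to $\cH_{\alpha+1}$:
\[
 Bf(n)=\frac1{\sqrt{1-p}}\,f(n),\qquad Af(n)=\sqrt{\frac p{1-p}}\,f(n+1).
\]
The identity gives $\alpha\|Bf\|^2=\sum_n(\alpha+n)|f(n)|^2\pi_\alpha(n)$ and $\alpha\|Af\|^2=\sum_nn|f(n)|^2\pi_\alpha(n)$. Thus
\begin{equation}\label{eq:AB}
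 Be_n=\sqrt{\frac{\alpha+n}\alpha}\,e_n,\qquad Ae_n=\sqrt{\frac n\alpha}\,e_{n-1}.
\end{equation}
The generators factorize as $k^+=\alpha A^*B$, $k^-=\alpha B^*A$ and $k^0=\frac\alpha2(B^*B+A^*A)$. This is a form of the familiar two-mode realization of $\mathfrak{su}(1,1)$.

Both $A$ and $B$ map $V_d\subset\cH_\alpha$ into $V_d\subset\cH_{\alpha+1}$. For the rest of this section we fix $d$ and regard them as maps between these $d$-dimensional spaces, with adjoints taken there. Operators on $V_d$ are extended by zero when needed.

\begin{Lemma}\label{lem:inverse}
Let $\alpha>0$ and $d\in\N$.
\begin{enumerate}
\item[(a)] $B^*B-A^*A=I$ and $BB^*-AA^*\geq(1-1/\alpha)I$.
\item[(b)] If $\tau$ is an operator on $V_d\subset\cH_{\alpha+1}$, then $N=\cL_{\alpha,1}(\tau)$ is an operator on $V_d\subset\cH_\alpha$, and
\begin{equation}\label{eq:inverse}
 \tau=BNB^*-ANA^* .
\end{equation}
If $\tau$ is diagonal, so is $N$.
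\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The first relation is immediate from \eqref{eq:AB}. The operator $BB^*-AA^*$ is diagonal. Its entries are $(\alpha-1)/\alpha$ for $n<d-1$, and $(\alpha+d-1)/\alpha$ for $n=d-1$.

(b) By \eqref{eq:q}, $N=\sum_{l\geq0}K_l\tau K_l^*$, where $K_le_n=\sqrt{q(n-l|n)}\,e_{n-l}$ for $l\leq n$ and $K_le_n=0$ for $l>n$. So $N$ acts on $V_d$, and it is diagonal when $\tau$ is. For $\beta=1$ we have $q(j|n)=\frac{n!\,(\alpha)_j}{j!\,(\alpha+1)_n}$. With $j=n-l\geq0$, this gives
\[
 BK_le_n=\sqrt{\frac{n!\,(\alpha+1)_j}{j!\,(\alpha+1)_n}}\;e_j,\qquad
 AK_le_n=\sqrt{\frac{n!\,(\alpha+1)_{j-1}}{(j-1)!\,(\alpha+1)_n}}\;e_{j-1},
\]
where the second expression is read as zero for $j=0$. Hence $BK_0=I$ and $AK_l=BK_{l+1}$. Since $K_l$ vanishes on $V_d$ for $l\geq d$, the sum
\[
 BNB^*-ANA^*=\sum_{l\geq0}\bigl((BK_l)\tau(BK_l)^*-(BK_{l+1})\tau(BK_{l+1})^*\bigr)
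\]
telescopes to $\tau$.
\end{proof}

\section{Passive states. Proof of Theorem~\ref{thm:passive}}\label{sec:passive}

We want to bound $S_m(N)$ from above in terms of $\tau$. By \eqref{eq:inverse}, this calls for a good test projection for $\tau$, adapted to the eigenvectors of $N$. The next lemma provides one.

\begin{Lemma}\label{lem:degree}
Let $V$, $V'$ be complex Hilbert spaces of dimension $d$, and let $A,B\colon V\to V'$ satisfy $B^*B-A^*A=I$. For every projection $Q$ of rank $m$ on $V$ there is a projection $P$ of rank $m$ on $V'$ such that
\[
 M=B^*PB-A^*PA
\]
commutes with $Q$, with $M\geq I$ on the range of $Q$ and $M\leq0$ on the kernel of $Q$.
\end{Lemma}

\begin{proof}
The cases $m=0$ and $m=d$ are trivial, so let $0<m<d$. Since $B^*B\geq I$, the map $B$ is invertible. Let $P$ be any projection of rank $m$ on $V'$, and put $M(P)=B^*PB-A^*PA$. If $Bx$ is in the range of $P$, then
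\[
 \la x,M(P)x\ra=\|Bx\|^2-\|PAx\|^2\geq\|Bx\|^2-\|Ax\|^2=\|x\|^2 .
\]
If $Bx$ is in the kernel of $P$, then $\la x,M(P)x\ra=-\|PAx\|^2\leq0$. These two conditions on $x$ define subspaces of dimensions $m$ and $d-m$. By the min-max principle, $M(P)$ has exactly $m$ eigenvalues in $[1,\infty)$ and $d-m$ eigenvalues in $(-\infty,0]$.

Let $\chi(t)=\min(1,\max(t,0))$. Then $\Gamma(P)=\chi(M(P))$ is the spectral projection of $M(P)$ for $[1,\infty)$. It has rank $m$ and depends continuously on $(A,B,P)$. So $\Gamma$ is a continuous map from the Grassmannian of rank-$m$ projections on $V'$ to the one on $V$. It remains to show that $\Gamma$ is onto.

Write $B=W(I+A^*A)^{1/2}$ with $W\colon V\to V'$ unitary. For $t\in[0,1]$, the pair
\[
 A_t=tA,\qquad B_t=W\bigl(I+t^2A^*A\bigr)^{1/2}
\]
also satisfies $B_t^*B_t-A_t^*A_t=I$. The associated maps $\Gamma_t$ form a homotopy from $\Gamma_1=\Gamma$ to the diffeomorphism $\Gamma_0(P)=W^*PW$. Both Grassmannians are compact connected manifolds without boundary, of the same dimension. The degree modulo two is a homotopy invariant, and it vanishes for maps that are not onto \cite[Chapter~5]{Hirsch}. Hence $\Gamma$ is onto, and we take $P$ with $\Gamma(P)=Q$.
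\end{proof}

\begin{Proposition}\label{prop:step}
Let $\alpha>0$. Let $\tau$ be a positive operator and $\omega$ a real diagonal operator on $V_d\subset\cH_{\alpha+1}$, with $S_m(\tau)\leq\tr(\Pi_m\omega)$ for $1\leq m\leq d$. Then
\[
 S_m\bigl(\cL_{\alpha,1}(\tau)\bigr)\leq\tr\bigl(\Pi_m\cL_{\alpha,1}(\omega)\bigr),\qquad1\leq m\leq d .
\]
\end{Proposition}

\begin{proof}
Let $N=\cL_{\alpha,1}(\tau)$ have eigenvalues $\nu_0\geq\dots\geq\nu_{d-1}\geq0$ on $V_d$. Put $\nu_d=0$ and $s_m=\nu_0+\dots+\nu_{m-1}$ for $1\leq m\leq d+1$.

Fix $m\leq d$. Let $Q$ project onto the span of orthonormal eigenvectors for $\nu_0,\dots,\nu_{m-1}$, and take $P$ and $M$ from Lemma~\ref{lem:degree}. The operator $X=N-\nu_mI$ on $V_d$ commutes with $Q$. On the range of $Q$ we have $X\geq0$ and $M\geq I$. On the kernel of $Q$ we have $X\leq0$ and $M\leq0$. Therefore
\[
 \tr(MX)\geq\tr(QX)=s_m-m\nu_m .
\]
By Lemma~\ref{lem:inverse}(a), $\tr M=\tr\bigl(P(BB^*-AA^*)\bigr)\geq m(1-1/\alpha)$. Using \eqref{eq:inverse} and $\nu_m\geq0$, we get
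\[
 S_m(\tau)\geq\tr(P\tau)=\tr(MN)=\tr(MX)+\nu_m\tr M\geq s_m-\frac m\alpha\,\nu_m .
\]
Since $\nu_m=s_{m+1}-s_m$, this says
\begin{equation}\label{eq:ineq}
 (\alpha+m)s_m-m\,s_{m+1}\leq\alpha S_m(\tau).
\end{equation}

For diagonal operators the corresponding relation is an equality. Let $\nu_n^\circ$ be the diagonal entries of $\cL_{\alpha,1}(\omega)$, so that $\nu_d^\circ=0$, and put $s_m^\circ=\nu_0^\circ+\dots+\nu_{m-1}^\circ$. By \eqref{eq:AB} and \eqref{eq:inverse},
\[
 \alpha\la e_n,\omega e_n\ra=(\alpha+n)\nu_n^\circ-(n+1)\nu_{n+1}^\circ,\qquad0\leq n<d .
\]
Summing over $n<m$ gives
\begin{equation}\label{eq:eq}
 (\alpha+m)s_m^\circ-m\,s_{m+1}^\circ=\alpha\tr(\Pi_m\omega).
\end{equation}
By \eqref{eq:ineq}, \eqref{eq:eq} and the hypothesis, the differences $\delta_m=s_m-s_m^\circ$ satisfy $(\alpha+m)\delta_m\leq m\,\delta_{m+1}$ for $1\leq m\leq d$. As $\delta_{d+1}=\delta_d$, the case $m=d$ gives $\delta_d\leq0$. Downward induction gives $\delta_m\leq0$ for all $m$.
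\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:passive}]
Write $\Lambda=\Lambda_{\alpha,\beta}$ and $\cL=\cL_{\alpha,\beta}$. Let $P$ be a projection of rank $k$ on $\cH_{\alpha+\beta}$ and $Q$ a projection of rank $m$ on $\cH_\alpha$. We claim that
\begin{equation}\label{eq:PQ}
 \tr\bigl(P\Lambda(Q)\bigr)\leq\tr\bigl(\Pi_k\Lambda(\Pi_m)\bigr).
\end{equation}
By approximation in trace norm, we may assume that the range of $P$ lies in some $V_d$ with $d\geq\max(k,m)$. For all $l\leq d$ we have $S_l(P)=\min(l,k)=\tr(\Pi_l\Pi_k)$. By \eqref{eq:compose}, $\cL$ is a composition of $\beta$ single steps. Each step preserves positivity, diagonality and support in $V_d$. So we may apply Proposition~\ref{prop:step} $\beta$ times, starting from $\tau=P$ and $\omega=\Pi_k$. This gives
\[
 \tr\bigl(Q\cL(P)\bigr)\leq S_m\bigl(\cL(P)\bigr)\leq\tr\bigl(\Pi_m\cL(\Pi_k)\bigr),
\]
which is \eqref{eq:PQ} by duality.

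Finally, the spectral theorem provides projections $Q_m$ of rank $m$ with
\[
 \rho=\sum_{m\geq1}(r_{m-1}-r_m)Q_m,\qquad\rho^\da=\sum_{m\geq1}(r_{m-1}-r_m)\Pi_m ,
\]
both series converging in norm. Summing \eqref{eq:PQ} with these non-negative weights yields $\tr(P\Lambda(\rho))\leq\tr(\Pi_k\Lambda(\rho^\da))$. Take the supremum over $P$. The explicit value of the right side follows from \eqref{eq:q}.
\end{proof}

\section{Classical limit. Proof of Theorem~\ref{thm:FK}}\label{sec:classical}

In the coordinate $y=|z|^2/(1-|z|^2)$, the image of $\mu$ is Lebesgue measure on $[0,\infty)$, and $D_s=\{y<s\}$. By \eqref{eq:psi}, $u_{\rho^\da}(z)=h_\rho(y)$ with
\begin{equation}\label{eq:h}
 h_\rho(y)=\sum_{j\geq0}r_j\,\frac{(\alpha)_j}{j!}\frac{y^j}{(1+y)^{\alpha+j}} .
\end{equation}
The weights in \eqref{eq:h} form the Pascal law with shape $\alpha$ and parameter $y/(1+y)$. It is the law of a Poisson variable whose mean is $y$ times a gamma variable of shape $\alpha$. So it increases stochastically with $y$, and $h_\rho$ is non-increasing.

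\begin{proof}[Proof of Theorem~\ref{thm:FK}]
We may assume $s>0$. Let $\beta\in\N$ and $\gamma=\alpha+\beta>1$. Let $T$ be the localization operator of $\Omega$ on $\cH_\gamma$, and put $k=\lceil(\gamma-1)s\rceil$. By \eqref{eq:resolution}, $0\leq T\leq I$ and $\tr T=(\gamma-1)s\leq k$. Computing the trace in an eigenbasis of $T$ shows that $\tr(T\sigma)\leq S_k(\sigma)$ for every positive bounded $\sigma$. Hence \eqref{eq:husimi} and Theorem~\ref{thm:passive} give
\[
 \int_\Omega u_\rho\,\dd\mu=\frac{\tr\bigl(T\Lambda_{\alpha,\beta}(\rho)\bigr)}{\gamma-1}\leq\frac1{\gamma-1}\sum_{n=0}^{k-1}\sum_{j=0}^nq(j|n)\,r_j=\int_0^{k/(\gamma-1)}g_\beta(y)\,\dd y ,
\]
where $g_\beta(y)=\sum_jq\bigl(j\,\big|\,\lfloor(\gamma-1)y\rfloor\bigr)r_j$.

Fix $y>0$ and $j$, and let $\beta\to\infty$ with $n=\lfloor(\gamma-1)y\rfloor$. Then $n/\beta\to y$, and
\[
 q(j|n)=\frac{(\alpha)_j}{j!}\,\frac{n!}{(n-j)!}\,\frac{\Gamma(\alpha+\beta)}{\Gamma(\beta)}\,\frac{\Gamma(\beta+n-j)}{\Gamma(\alpha+\beta+n)}\longrightarrow\frac{(\alpha)_j}{j!}\frac{y^j}{(1+y)^{\alpha+j}} .
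\]
Both sides are probability weights in $j$, so the convergence holds in total variation. Thus $g_\beta(y)\to h_\rho(y)$. Since $0\leq g_\beta\leq r_0$ and $k/(\gamma-1)\to s$, bounded convergence gives
\[
 \int_\Omega u_\rho\,\dd\mu\leq\int_0^sh_\rho(y)\,\dd y=\int_{D_s}u_{\rho^\da}\,\dd\mu .\qedhere
\]
\end{proof}

\section{Coherent states. Proof of Theorem~\ref{thm:coherent}}\label{sec:coherent}

To reach non-integer $\beta$, we apply Theorem~\ref{thm:FK} in both factors of $\cH_\alpha\otimes\cH_\beta$.

\begin{Proposition}\label{prop:two}
Let $\alpha,\beta>0$ with $\gamma=\alpha+\beta>1$. For positive compact operators $\rho$ on $\cH_\alpha$ and $\tau$ on $\cH_\beta$,
\[
 \tr\bigl(J^*(\rho\otimes\tau)J\bigr)\leq\tr\bigl(J^*(\rho^\da\otimes\tau^\da)J\bigr).
\]
\end{Proposition}

\begin{proof}
By \eqref{eq:resolution} on $\cH_\gamma$ and $J\psi_z=\psi_z\otimes\psi_z$, the left side equals $(\gamma-1)\int u_\rho u_\tau\,\dd\mu$. Likewise the right side equals $(\gamma-1)\int_0^\infty h_\rho h_\tau\,\dd y$.

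Let $u^\#$ denote the non-increasing rearrangement on $(0,\infty)$ of a non-negative function $u$ on $(\D,\mu)$. As $\mu$ has no atoms, $\int_0^su^\#\dd y=\sup_{\mu(\Omega)=s}\int_\Omega u\,\dd\mu$. So Theorem~\ref{thm:FK} says that
\[
 \int_0^su_\rho^\#\,\dd y\leq\int_0^sh_\rho\,\dd y,\qquad\int_0^su_\tau^\#\,\dd y\leq\int_0^sh_\tau\,\dd y
\]
for all $s>0$. By Hardy's lemma, such inequalities imply the corresponding inequalities for integrals against any non-negative non-increasing function. Together with the Hardy--Littlewood inequality (see \cite[Chapter~2]{BS} for these facts), we obtain
\[
 \int u_\rho u_\tau\,\dd\mu\leq\int_0^\infty u_\rho^\#u_\tau^\#\,\dd y\leq\int_0^\infty h_\rho u_\tau^\#\,\dd y\leq\int_0^\infty h_\rho h_\tau\,\dd y .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coherent}]
Write $\Lambda=\Lambda_{\alpha,\beta}$ and $\mathcal C=\mathcal C_{\alpha,\beta}$.

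(i) \emph{Majorization.} By convexity of $S_k$, it suffices to treat $\rho=ff^*$ with $\|f\|=1$. Define $M_f\colon\cH_\beta\to\cH_\gamma$ by $M_fg=J^*(f\otimes g)$. Then $\Lambda(ff^*)=M_fM_f^*$ is trace class and has the same non-zero eigenvalues as $M_f^*M_f$. For a projection $P$ of rank $k$ on $\cH_\beta$, Proposition~\ref{prop:two} and \eqref{eq:q} give
\[
 \tr(PM_f^*M_f)=\tr\bigl(J^*(ff^*\otimes P)J\bigr)\leq\tr\bigl(J^*(e_0e_0^*\otimes\Pi_k)J\bigr)=\sum_{n=0}^{k-1}q(0|n)=\sum_{n=0}^{k-1}\frac{(\beta)_n}{(\gamma)_n}.
\]
Taking the supremum over $P$ proves \eqref{eq:main}.

(ii) \emph{Equality for $k=1$.} Suppose that $\rho$ is a state with $\|\Lambda(\rho)\|=1$. As $\Lambda(\rho)$ is compact, there is a unit vector $F$ with $\la JF,(\rho\otimes I)JF\ra=1$. This forces $\rho=ff^*$ and $JF=f\otimes g$ for unit vectors $f$ and $g$. In other words,
\[
 F(n_1+n_2)=f(n_1)g(n_2),\qquad n_1,n_2\in\N_0 .
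\]
Pick $n$ with $F(n)\neq0$. From $F(n)=f(0)g(n)=f(n)g(0)$ we get $f(0)\neq0$ and $g(0)\neq0$. Next, $f(j+1)g(0)=f(j)g(1)$ for all $j$, so $f$ is a geometric sequence. Since $f\in\cH_\alpha$, it is a multiple of $\cE_z$ with $|z|<1$. Thus $\rho$ is coherent.

(iii) \emph{Entropy.} For $x\in[0,1]$ we have $-x\log x=-x+\int_0^1\min(x,t)\,\dd t/t$. Hence the entropy of a state $\sigma$ is
\[
 H(\sigma)=-1+\int_0^1\tr\min(\sigma,t)\,\frac{\dd t}t,\qquad\tr\min(\sigma,t)=1-\max_{k\geq0}\bigl(S_k(\sigma)-kt\bigr),
\]
with $S_0=0$. Let $\sigma=\mathcal C(\rho)$ and $\sigma_0=\mathcal C(e_0e_0^*)$. The $n$th eigenvalue of $\sigma_0$ is of order $n^{-\alpha}$, so $H(\sigma_0)<\infty$. By (i), $\tr\min(\sigma,t)\geq\tr\min(\sigma_0,t)$ for all $t$. If $\rho$ is not coherent, then $\|\sigma\|<\|\sigma_0\|$ by (ii), and the last inequality is strict for $\|\sigma\|<t<\|\sigma_0\|$. So $H(\sigma)>H(\sigma_0)$. Coherent states attain $H(\sigma_0)$, because their outputs are unitarily equivalent to $\sigma_0$.
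\end{proof}

\appendix
\section{Weighted Bergman spaces}\label{app}

We record the standard dictionary with the holomorphic realization used in \cite{Kulikov,LS21,RT}. The map $e_n\mapsto\sqrt{(\alpha)_n/n!}\,z^n$ identifies $\cH_\alpha$ with the space of holomorphic functions on $\D$ with reproducing kernel $(1-z\bar w)^{-\alpha}$. For $\alpha=1$ this is the Hardy space. For $\alpha>1$ it is the Bergman space with norm
\[
 \|f\|_\alpha^2=(\alpha-1)\int_\D|f(z)|^2\bigl(1-|z|^2\bigr)^\alpha\mu(\dd z).
\]
The Husimi function of $ff^*$ becomes $|f(\bar z)|^2(1-|z|^2)^\alpha$. The operator $T_\Omega$ becomes the Toeplitz operator whose symbol is the indicator of the mirror image of $\Omega$ in the real axis. After a Cayley transform, it is a localization operator for the Cauchy wavelet \cite{DaP,RT}.

By \eqref{eq:q}, $J^*(f\otimes g)$ becomes the pointwise product $fg$, so $M_f$ is multiplication by $f$. Theorem~\ref{thm:coherent} is therefore equivalent, apart from its equality statement, to the following sharp inequality. For $\alpha>1$, $\beta>0$, $f\in\cH_\alpha$ and orthonormal $g_1,\dots,g_k\in\cH_\beta$,
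\[
 \sum_{i=1}^k\|fg_i\|_{\alpha+\beta}^2\leq\|f\|_\alpha^2\sum_{n=0}^{k-1}\frac{(\beta)_n}{(\alpha+\beta)_n}.
\]
Equality holds when $f$ is constant and the $g_i$ span the polynomials of degree less than $k$.

\end{document}
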